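\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Unstable minimal surfaces of prescribed genus]{Unstable minimal surfaces of prescribed genus spanning arbitrary rectifiable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any finite system of disjoint rectifiable Jordan curves in $\R^n$ and any genus, we prove a mountain pass theorem for the area. We also show that, apart from discs, an isolated local minimizer is accompanied by a saddle point of the same topological type and Morse index at most one, unless the curves bound a stable surface of lower type which is not a local minimizer.
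\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\R^n$ be a union of $k$ disjoint oriented rectifiable Jordan curves. Douglas \cite{douglas} showed that $\Gamma$ bounds a connected surface of least area among those of genus $g$, provided that every simpler topological type has a larger infimum. A proof by degeneration of conformal structures is given in \cite{jost}.

Minimal surfaces which do not minimize are harder to find. For discs, the mountain pass theorem is due to Morse--Tompkins \cite{mt} and Shiffman \cite{shif}; it holds for all rectifiable curves \cite{shif2}, and Struwe \cite{struwe} gave it a modern form. For other types the conformal structure can degenerate along a min-max sequence. Jost and Struwe \cite{js} developed a Morse--Conley theory in which the topological type is allowed to vary, under smoothness, convexity and nondegeneracy hypotheses.

Convexity also appears in the mountain pass theorems for embedded hypersurfaces of De Lellis--Ramic \cite{dlr} and Montezuma \cite{mont}, which do not prescribe the topology. Harmonic replacement was used for discs with boundary by Lin--Sun--Zhou \cite{lsz}. Pigati \cite{pig} obtained surfaces of bounded genus, in any codimension, with free boundary on a smooth submanifold. In these constructions a handle can disappear in the limit, so that they give at best an upper bound on the genus.

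A second solution of the \emph{same} type is known to exist in special situations. The model is the pair of catenoids spanning two nearby coaxial circles, which was extended to convex planar curves by Meeks--White \cite{mw}. White's degree theory \cite{whitedeg} gives such results in any genus, for embedded surfaces spanning a curve on the boundary of a mean convex region in $\R^3$. This suggests the following.

\begin{problem}
Does the mountain pass theorem hold in every genus for an arbitrary $\Gamma$? When does a locally minimizing surface force the existence of a saddle point of the same topological type?
\end{problem}

We answer the first question affirmatively and give a general criterion for the second. Fix $g\ge0$ and let $\M$ be the set of branched minimal surfaces spanning $\Gamma$, possibly disconnected, with total genus at most $g$. A surface in $\M$ has \emph{full type} if it is connected and has genus $g$, and \emph{lower type} otherwise. Surfaces are compared through a distance $d$ between the associated oriented varifolds. Local minimality refers to this distance and to competitors of genus $g$, and the index is computed with ambient vector fields vanishing near $\Gamma$. Precise definitions are in Section \ref{notsec}.

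\begin{thm}\label{main}
Assume $(g,k)\neq(0,1)$. Let $f_0\in\M$ be an isolated local minimizer, and assume that no surface of lower type in $\M$ induces the same varifold. Then there exists $f\in\M$, with area larger than that of $f_0$, which is not a local minimizer and satisfies one of the following:
\begin{itemize}
\item[(i)] $f$ has full type and index at most one;
\item[(ii)] $f$ has lower type and index zero.
\end{itemize}
\end{thm}

The curves are only assumed to be \emph{rectifiable}, their position is arbitrary, and so is the codimension. Alternative (ii) describes a stable surface whose area can nonetheless be decreased, for instance by opening a neck along a self-intersection. It is excluded by a hypothesis on the lower types alone.

\begin{corollary}\label{cor}
Assume that $(g,k)\ne(0,1)$, that $\Gamma$ is smooth, and that every surface of lower type in $\M$ is a smooth embedding with no nonzero Jacobi field vanishing on $\Gamma$.
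\begin{itemize}
\item[(i)] If $\Gamma$ bounds a strictly stable smooth embedded surface of full type, then it bounds a second minimal surface of full type, which has larger area and index at most one, and is not a local minimizer.
\item[(ii)] If Douglas' condition holds, namely if no surface of lower type has least area in $\M$, then $\Gamma$ bounds at least two minimal surfaces of full type.
\end{itemize}
\end{corollary}

If we only ask for an upper bound on the genus, there is no alternative to exclude.

\begin{thm}\label{mp}
Let $f_0\in\M$ be an isolated local minimizer and let $f_1\in\M$ be another surface, with $d(f_0,f_1)>0$ and area at most that of $f_0$. Then there exists $f\in\M$, with area larger than that of $f_0$ and index at most one, which is not a local minimizer.
\end{thm}

The existence statement extends to any number of parameters. Below, $\X$ is the space of maps from a fixed surface of genus $g$ which span $\Gamma$, and $A$ is the area.

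\begin{thm}\label{width}
Let $Z$ be a compact metric space and $Z_0\subseteq Z$ a closed subset, possibly empty. Fix a homotopy class, relative to $Z_0$, of continuous maps $U:Z\to\X$ and let $W:=\inf_U\max_Z A(U)$. If $W>\sup_{Z_0}A(U)$, then some $f\in\M$ has area $W$.
\end{thm}

As in Colding--Minicozzi \cite{cm} and Zhou \cite{zhou}, we choose conformal structures which make the energy close to the area, and then decrease the energy. In $\R^n$ a single global harmonic replacement is enough. The resulting maps converge with no loss of area, thanks to an estimate of Morse--Tompkins \cite{mt2} which involves only the length of the boundary.

To preserve the genus, we run the min-max over paths joining $f_0$ to the \emph{set of all} maps which collapse a noncontractible curve. Suppose that an almost optimal path approaches an unstable surface of lower type. An ambient flow then lowers the area by a definite amount, while collapsing the handle which is disappearing costs arbitrarily little. This produces a path which is better than optimal. The use of ambient flows to leave an unstable surface follows Marques--Neves \cite{mn}.

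Section \ref{harmsec} contains the estimates for harmonic maps and Section \ref{cptsec} the compactness theorem. The deformations are built in Section \ref{defsec} and combined in Section \ref{finalsec}.

We do not prove the full Morse inequalities. Theorem \ref{main} suggests that, when all surfaces in $\M$ are embedded and nondegenerate, they hold for each topological type separately. We also point out that, for surfaces with self-intersections or branch points, our index could be smaller than the one computed with all variations of the map.

\section{Notation}\label{notsec}

\begin{itemize}
\item We write $\Gamma=\Gamma_1\cup\dots\cup\Gamma_k\subset\R^n$, with $n\ge3$, and we identify $\Gamma_i$ with its arclength parametrization. A \emph{monotone parametrization} of $\Gamma_i$ is a map $\Gamma_i\circ\psi$, where $\psi$ is a continuous nondecreasing map of degree one between oriented circles. We fix a closed ball $\B$, centered at $0$ and of radius $R$, containing $\Gamma$ in its interior.

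\item $\Sigma$ is a compact connected oriented surface of genus $g$, with boundary circles $C_1,\dots,C_k$. The space $\X$ consists of the maps $u\in C^0\cap W^{1,2}(\Sigma,\B)$ such that each $u|_{C_i}$ is a monotone parametrization of $\Gamma_i$. It has the topology of $C^0\cap W^{1,2}$. We call $\X_0$ the subset where the maps $\psi$ are Lipschitz.

\item $\D\subset\X$ is the set of maps which are constant in a neighborhood of some noncontractible simple closed curve in the interior of $\Sigma$.

\item In oriented coordinates, $Ju:=\de_1u\wedge\de_2u$ and $A(u):=\int|Ju|$. For a smooth conformal structure $\gamma$ we let $E(u,\gamma):=\frac12\int|\nabla u|^2$. The inequality $A\le E$ holds for the integrands, with equality where $u$ is weakly conformal. We write $A(u;\Omega)$ for the area on a subset $\Omega$ of the domain.

\item For maps $u,v$ into $\B$, possibly with different domains, we set
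\[ d(u,v):=\sup_\phi\Big|\int\phi(u,Ju)-\int\phi(v,Jv)\Big|. \]
Here $\phi(x,\xi)$ ranges over the functions which are positively $1$-homogeneous and $1$-Lipschitz in $\xi\in\Lambda_2\R^n$, and $|\xi|$-Lipschitz in $x$. Thus $|A(u)-A(v)|\le d(u,v)$, and $d(u,v)=0$ means that the oriented varifolds agree. If the domain is the same,
\begin{equation}\label{dist}
d(u,v)\le\int|u-v|\,|Ju|+\int(|\nabla u|+|\nabla v|)\,|\nabla(u-v)|.
\end{equation}

\item $\M$ is the set of maps $f:S\to\R^n$ with the following properties. The domain is a compact Riemann surface with no closed components, whose genera add up to at most $g$. The map is continuous, has finite area, is harmonic and weakly conformal in the interior, and restricts to an orientation preserving homeomorphism $\de S\to\Gamma$. Its image lies in the convex hull of $\Gamma$.

\item We say that $f\in\M$ is a \emph{local minimizer} if, for some $\delta>0$, we have $A(u)\ge A(f)$ for all $u\in\X$ with $d(u,f)<\delta$. It is \emph{isolated} if, for some $\delta>0$, no $f'\in\M$ with the same area has $0<d(f,f')<\delta$.

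\item By a \emph{field} we mean a smooth vector field $X$ with compact support in $\operatorname{int}\B\setminus\Gamma$. Fields are normed by $L^2$, and $F^X_s$ denotes the flow, which preserves $\X$ and $\D$. We call $\ell_v(X)$ and $q_v(X)$ the first and second derivatives of $A(F_s^X\circ v)$ at $s=0$. These are a linear and a quadratic form in $X$, and they are continuous in $v$ with respect to $d$. For $f\in\M$ we have $\ell_f=0$, and the \emph{index} of $f$ is the largest dimension of a space of fields on which $q_f$ is negative definite. For smooth embeddings this is the usual Morse index.
\end{itemize}

\section{Background on degenerations and strict stability}\label{backsec}

We use the Deligne--Mumford compactness theorem for bordered surfaces with marked points on the boundary, in the following form.

\begin{thm}[degeneration of conformal structures]\label{dm}
Let $\gamma_j$ be conformal structures on $\Sigma$ and, for each $j$, mark three points on each $C_i$. Up to subsequences, there exist a compact Riemann surface $S^*$, possibly disconnected and with boundary, and a finite set $P\subset S^*$, with the following properties.

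Identify disjoint punctured neighborhoods of the points of $P$ conformally with $[0,\infty)\times S^1$ or $[0,\infty)\times[0,\pi]$, with coordinates $(t,\theta)$, and let $K_T$ be $S^*\setminus P$ with the regions $\{t>T\}$ removed. There are orientation preserving embeddings $\iota_j:K_{T_j}\to\Sigma$, with $T_j\to\infty$, which avoid the marked points, satisfy $\iota_j^{-1}(\de\Sigma)=\de S^*\cap K_{T_j}$, and are such that $\iota_j^*\gamma_j$ converges smoothly on compact sets to the structure of $S^*$. For fixed $T$ and large $j$, each component of $\Sigma\setminus\iota_j(K_T)$ is one of the following:
\begin{itemize}
\item[(a)] a noncontractible annulus in the interior of $\Sigma$, bounded by two of the circles $\iota_j(\{t=T\})$, whose modulus tends to infinity;
\item[(b)] a disc bounded by two of the arcs $\iota_j(\{t=T\})$ and by two arcs of $\de\Sigma$ without marked points;
\item[(c)] a disc bounded by one of the arcs $\iota_j(\{t=T\})$ and by an arc of $\de\Sigma$ with exactly one marked point.
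\end{itemize}
If $(\Sigma,\gamma_j)$ contains noncontractible annuli with modulus tending to infinity, then a component of kind (a) is present.
\end{thm}

This is obtained from the complete hyperbolic metrics on the doubles of $\Sigma$, punctured at the marked points; see \cite[Chapter IV]{hum} and \cite{liu}. A short closed geodesic is either disjoint from its mirror image, which gives (a), or crosses the fixed locus twice, which gives (b). It cannot lie in the fixed locus, since every $C_i$ is punctured. The cusps give (c). The last statement holds because an annulus of large modulus is homotopic to a short geodesic.

The next result, which extends a theorem of White \cite{whitemm}, is needed only for Corollary \ref{cor}.

\begin{thm}[Inauen--Marchese \cite{im}]\label{imthm}
Let $S\subset\R^n$ be a smooth compact oriented embedded minimal surface with boundary, which is strictly stable. Then every integral current which has the same boundary, differs from $S$, and is sufficiently close to $S$ in the flat norm has larger mass.
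\end{thm}

Every map $u$ in $\X$ or $\M$ induces an integral current with boundary $\Gamma$ and mass at most $A(u)$, and convergence with respect to $d$ implies flat convergence of these currents. Hence a surface as in Theorem \ref{imthm} is an isolated local minimizer.

\section{Three lemmas on harmonic maps}\label{harmsec}

The first two lemmas are forms of the area estimate of Morse--Tompkins \cite{mt2}. Neither requires a bound on the energy.

\begin{lemma}[area of a Poisson extension]\label{poisson}
Let $\psi:\R\to\R^n$ be continuous, with finite variation measure $\mu$, and let $h$ be its bounded harmonic extension to $\{y>0\}$. Then
\[ A(h;\{y<t\})\le\frac12\iint\Phi\Big(\frac t{|\alpha-\beta|}\Big)\,d\mu(\alpha)\,d\mu(\beta), \]
for a universal increasing function $\Phi\le\frac12$ with $\Phi(0^+)=0$. In particular, a harmonic map on a closed Jordan domain with boundary values of length $L$ has area at most $L^2/4$.
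\end{lemma}

\begin{proof}[Proof of Lemma \ref{poisson}]
Let $\omega_\alpha(z):=1-\frac1\pi\arg(z-\alpha)$ be the harmonic measure of $(\alpha,\infty)$. Then $h=\psi(-\infty)+\int\omega_\alpha\,d\psi(\alpha)$, so that
\[ Jh=\frac12\iint\det\nabla(\omega_\alpha,\omega_\beta)\,d\psi(\alpha)\wedge d\psi(\beta). \]
For $\alpha\ne\beta$, the map $(\omega_\alpha,\omega_\beta)$ is a diffeomorphism of the half-plane onto an open triangle of area $\frac12$. Define $\Phi(s)$ to be the area of the image of $\{y<s\}$ when $|\alpha-\beta|=1$. The estimate follows by scaling. For the last claim, use a Riemann map and let $t\to\infty$.
\end{proof}

\begin{lemma}[no area near the boundary]\label{layer}
Let $D_r^+$ be the upper half-disc of radius $r$. Let $v_j:D_2^+\to\B$ be harmonic and continuous up to $(-2,2)$. Assume that the length of $v_j|_I$ tends to zero with the length of the interval $I\subset(-2,2)$, uniformly in $j$ and $I$. Then
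\[ \lim_{t\to0}\ \sup_jA(v_j;D_{1/2}^+\cap\{y<t\})=0. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{layer}]
Take $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $h_j$ be the harmonic extension of $\zeta v_j|_\R$. The corresponding measures $\mu_j$ have bounded mass and are uniformly small on small intervals. Splitting the integral in Lemma \ref{poisson} into the regions $|\alpha-\beta|<\sqrt t$ and $|\alpha-\beta|\ge\sqrt t$, we see that $A(h_j;\{y<t\})\to0$ uniformly.

The map $v_j-h_j$ is bounded and vanishes on $(-1,1)$. By reflection, its gradient is bounded on $D^+_{1/2}$, and there $|Jv_j|\le|Jh_j|+C|\nabla h_j|+C$. Finally, $|\nabla\omega_\alpha(z)|\le|z-\alpha|^{-1}$ shows that the integral of $|\nabla h_j|$ on $D_{1/2}^+\cap\{y<t\}$ is at most $C\sqrt t$.
\end{proof}

Given $u\in\X$ and $\gamma$, the \emph{harmonic replacement} of $u$ is the $\gamma$-harmonic map $h\in\X$ with the same boundary values. With $w:=u-h$ we have
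\begin{equation}\label{pyth}
E(h+sw,\gamma)=E(h,\gamma)+s^2E(w,\gamma).
\end{equation}

\begin{lemma}[small energy drop implies small displacement]\label{close}
If $E(u,\gamma)\le\Lambda$, then $d(u,h)\le C(R,\Lambda)\,E(w,\gamma)^{1/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{close}]
We have $\Delta|h|^2=2|\nabla h|^2$. If $w$ is smooth and compactly supported, testing with $|w|^2$ gives
\[ \int|w|^2|\nabla h|^2\le2R\int|w|\,|\nabla h|\,|\nabla w|,\qquad\text{so}\qquad\int|w|^2|\nabla h|^2\le4R^2\int|\nabla w|^2. \]
By Fatou's lemma this holds for all $w\in W_0^{1,2}$. Now apply \eqref{dist} to the pair $(h,u)$, together with the Cauchy--Schwarz inequality.
\end{proof}

\section{Compactness of almost conformal harmonic maps}\label{cptsec}

\begin{thm}[convergence with no loss of area]\label{cpt}
Let $u_j\in\X$ be $\gamma_j$-harmonic, with $E(u_j,\gamma_j)\le\Lambda$ and $E(u_j,\gamma_j)-A(u_j)\to0$. Up to subsequences, there exists $f\in\M$ such that:
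\begin{itemize}
\item[(i)] $d(u_j,f)\to0$;
\item[(ii)] if $(\Sigma,\gamma_j)$ contains noncontractible annuli with modulus tending to infinity, then $f$ has lower type;
\item[(iii)] if $f$ has lower type, there are noncontractible simple closed curves $c_j$ in the interior of $\Sigma$ with $\diam u_j(c_j)\to0$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{cpt}]
Fix three distinct points on each $\Gamma_i$. They divide $\Gamma$ into $3k$ closed embedded arcs, which we call \emph{basic}. Mark on $\de\Sigma$ one preimage under $u_j$ of each of these points, apply Theorem \ref{dm}, and set $v_j:=u_j\circ\iota_j$. An arc of $\de\Sigma$ without marked points is mapped monotonically into a basic arc. Hence its image has small length whenever the images of its endpoints are close.

\emph{Step 1: the thick part.} Near a boundary point of $S^*\setminus P$, the Courant--Lebesgue lemma provides small half-circles on which $v_j$ has small length. By the previous observation, $v_j$ also has small length on the boundary interval they cut off. By the maximum principle, the maps $v_j$ are locally equicontinuous up to the boundary.

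So, along a subsequence, $v_j\to f$ locally uniformly on $S^*\setminus P$ and smoothly in the interior. The limit is harmonic and has finite energy. It is weakly conformal, because the integrand of $E-A$ is nonnegative. On compact intervals of $\de S^*\setminus P$ it is monotone, and the lengths converge. We can apply Lemma \ref{layer} in isothermal half-disc charts for $\iota_j^*\gamma_j$, chosen to converge smoothly. It shows that, for fixed $T$, the area of $v_j$ in a thin neighborhood of $\de S^*\cap K_T$ is uniformly small.

\emph{Step 2: the thin part.} Fix a large $T$. For large $j$, in each end we can choose $t\in[T,2T]$ such that
\begin{equation}\label{cut}
\int|\de_\theta v_j(t,\theta)|^2\,d\theta\le C/T.
\end{equation}
Cutting $\Sigma$ along these curves, we obtain pieces of kinds (a), (b) and (c), which cover $\Sigma\setminus\iota_j(K_{2T})$. Below, ``small'' means tending to zero as $j\to\infty$ and then $T\to\infty$.

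In a piece of kind (c), the arc of $\de\Sigma$ is mapped monotonically into the union of two adjacent basic arcs, which is an embedded arc. The images of its endpoints are $CT^{-1/2}$-close, so its image has small length.

In a piece of kind (b), the two arcs of $\de\Sigma$ are mapped onto subarcs $I_1,I_2$ of basic arcs. They do not overlap, and their endpoints are pairwise $CT^{-1/2}$-close. If their lengths were not small, in the limit we would get two nonoverlapping subarcs of basic arcs with the same two distinct endpoints. Their union would be one of the curves $\Gamma_i$, which is impossible since $\Gamma_i$ consists of three basic arcs.

Thus, on pieces of kinds (b) and (c), the boundary values of $u_j$ have small length. By Lemma \ref{poisson} and the maximum principle, both the area and the diameter of the image are small.

On a piece of kind (a) we compare $u_j$ with a competitor having the same boundary values. On a cylinder of length one adjacent to each boundary circle, interpolate linearly between the boundary values and their mean. By \eqref{cut} this costs energy $C/T$. On the remaining annulus, interpolate between the two means using the capacitary potential, whose energy tends to zero with $j$. Since $u_j$ minimizes the energy, its area on the piece is small.

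\emph{Step 3: the limit.} The map $f$ extends harmonically across interior points of $P$, being bounded. By the diameter estimate of Step 2, it extends continuously to the boundary points of $P$. Let $S$ be the union of the components of $S^*$ on which $f$ is not constant; none of them is closed. Since $K_T$ embeds in $\Sigma$, their genera add up to at most $g$.

The map $f$ cannot be constant on an interval of $\de S$: by reflection and conformality its gradient would vanish there, and hence on a whole component. So $f$ maps each circle of $\de S$ to some $\Gamma_i$ by a covering of positive degree. By Steps 1 and 2, no boundary length is lost in the limit. Hence the degrees over each $\Gamma_i$ add up to one, and $f|_S\in\M$.

The area of $u_j$ is small on the thin part and near the boundary, and the convergence is smooth elsewhere. This proves (i).

\emph{Step 4: the topological type.} Under the assumption in (ii), there is a piece of kind (a); let $c$ be its core curve. If $c$ does not separate $\Sigma$, the genus of $S$ is less than $g$. The same holds if one side of $c$ is disjoint from $\de\Sigma$, since that side has positive genus and contains no component of $S$. Otherwise both sides contain components of $S$. In all cases $f$ has lower type.

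For (iii), if there is a piece of kind (a) we take one of the circles in \eqref{cut}, letting $T\to\infty$ slowly. If there is none, consider a component $Q$ of the closure of $\Sigma\setminus\iota_j(K_{2T}\cap S)$. It is a union of boundedly many parts of pieces of kinds (b) and (c), and of thick parts on which $f$ is constant. So $\diam u_j(Q)$ is small.

Since $f$ is injective on $\de S$, the region $Q$ is attached to $\iota_j(K_{2T}\cap S)$ along exactly one arc. It cannot contain a whole circle $C_i$, so $\de Q$ is connected. If every $Q$ is a disc, then $S$ is homeomorphic to $\Sigma$ and $f$ has full type. Otherwise some $Q$ has positive genus, and we take for $c_j$ a nonseparating curve in it.
\end{proof}

Applying Theorem \ref{cpt} to each component of the domain, with the curves it spans, we also see that $\{f\in\M:A(f)\le\Lambda\}$ is compact with respect to $d$.

\section{Deformation lemmas}\label{defsec}

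\subsection{What the lemmas are for}

Lemma \ref{tighten} replaces a family with one whose members of almost maximal area are harmonic and almost conformal, so that Theorem \ref{cpt} applies to them. Lemma \ref{wall} shows that a path must rise by a definite amount in order to leave an isolated local minimizer, or to reach $\D$ from it.

The other two lemmas join a map to $\D$ with a small increase in area. Lemma \ref{neck} does so on a long conformal cylinder. It is needed because harmonic replacement moves the endpoint of a path out of $\D$. Lemma \ref{collapse} works in the target instead, and so it also applies to a handle which disappears at a point of $\Gamma$, where no long cylinder need be present.

\subsection{Statements and proofs}

\begin{lemma}[tightening a family]\label{tighten}
Let $Z$ be a compact metric space, let $U:Z\to\X$ and $\beta:Z\to[0,1]$ be continuous, and let $\eps>0$. There is a continuous family of smooth conformal structures $\gamma_z$ with
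\begin{equation}\label{almost}
E(U(z),\gamma_z)<A(U(z))+\eps.
\end{equation}
At one given point, $\gamma_z$ can be any structure satisfying \eqref{almost}. If $H(z)$ is the harmonic replacement of $U(z)$, then $V:=(1-\beta)U+\beta H$ is homotopic to $U$ in $\X$, relative to $\{\beta=0\}$, and
\[ A(V(z))\le E(V(z),\gamma_z)<A(U(z))+\eps. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{tighten}]
Fix a background metric. A conformal structure is then a field $a$ of positive symmetric endomorphisms with $\det a=1$, and $E(u,a)=\frac12\int\tr(a\,du^*du)$. By Lemma \ref{morrey}, for each $z$ some $a$ satisfies \eqref{almost}, and it does so in a neighborhood of $z$.

Combine finitely many of these fields with a partition of unity on $Z$, using only the prescribed one at the given point. The resulting field $\bar a_z$ satisfies \eqref{almost} by linearity, and $\det\bar a_z\ge1$ by concavity of $\sqrt{\det}$. Dividing by $\sqrt{\det\bar a_z}$ can only decrease the energy, and gives $\gamma_z$.

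The family $H$ is continuous in $W^{1,2}$ by the Lax--Milgram theorem. It is continuous in $C^0$ by Schauder estimates if the boundary values are smooth, and in general by approximation and the maximum principle. The remaining claims follow from linear interpolation and \eqref{pyth}.
\end{proof}

\begin{lemma}[a barrier around a local minimizer]\label{wall}
Let $f_0\in\M$ be an isolated local minimizer. For every sufficiently small $\delta>0$ there exists $b>A(f_0)$ such that $A(u)\ge b$ for all $u\in\X$ with $d(u,f_0)=\delta$. If no surface of lower type in $\M$ induces the same varifold as $f_0$, the same can be arranged for all $u\in\D$ with $d(u,f_0)\le\delta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{wall}]
Take $\delta$ such that $f_0$ is minimizing and isolated within distance $2\delta$. If a claim fails, there are maps $u_j$ in the corresponding set with $A(u_j)\to A(f_0)$. By Lemma \ref{morrey} we can choose $\gamma_j$ with $E(u_j,\gamma_j)\to A(f_0)$. When $u_j\in\D$, we modify $\gamma_j$ where $u_j$ is constant, so as to create a noncontractible annulus of modulus at least $j$.

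Let $h_j$ be the harmonic replacement and $w_j:=u_j-h_j$. By \eqref{dist} we have $d(u_j,u_j-sw_j)\le Cs$. For a fixed small $s>0$, local minimality and \eqref{pyth} then give
\[ A(f_0)\le A(u_j-sw_j)\le E(u_j,\gamma_j)-(2s-s^2)E(w_j,\gamma_j). \]
Hence $E(w_j,\gamma_j)\to0$, and $d(u_j,h_j)\to0$ by Lemma \ref{close}. So Theorem \ref{cpt} applies to $h_j$ and yields $f\in\M$ with $A(f)=A(f_0)$. In the first case $d(f,f_0)=\delta$, which contradicts the fact that $f_0$ is isolated. In the second case $f$ has lower type and $d(f,f_0)\le\delta$, so that $d(f,f_0)=0$, again a contradiction.
\end{proof}

\begin{lemma}[pinching a long cylinder]\label{neck}
Let $h\in\X$ be harmonic on a noncontractible conformal cylinder $[-L,L]\times S^1\subset\Sigma$, with $L\ge2$. Then $h$ can be joined to $\D$ by a path in $\X$ with area at most $A(h)+CR^2/L^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{neck}]
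The interior gradient estimate on the universal cover gives $|\nabla h|\le CR/L$ on $[-1,1]\times S^1$. Take $\chi\in C_c^\infty((-1,1),[0,1])$ equal to $1$ near $0$, and use the path $h-s\chi(t)(h-h(0,0))$, for $0\le s\le1$.
\end{proof}

\begin{lemma}[collapsing a curve with small image]\label{collapse}
Let $v\in\X$ be harmonic for some conformal structure, let $F$ be a diffeomorphism of $\B$ fixing $\Gamma$ pointwise, and set $w:=F\circ v$. Assume that $w(c)\subset B_\eps(p)$, for some $p\in\B$ and some noncontractible simple closed curve $c$ in the interior of $\Sigma$. Then $w$ can be joined to $\D$ by a path in $\X$ with area at most
\[ A(w)+C\,A\big(w;w^{-1}(B_{2\eps}(p))\big)+C\eps\operatorname{Lip}(F)\operatorname{length}(\Gamma), \]
where $C$ is a universal constant.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{collapse}]
Near each $C_i$ use conformal coordinates $(x,y)\in S^1\times[0,y_1)$. There $v$ is the sum of the bounded harmonic extension of its trace to the half-cylinder and of a smooth map vanishing on $\{y=0\}$. The first term is a convolution of the trace with a probability measure. Therefore, for small $y_0$,
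\begin{equation}\label{len}
\int_{S^1}|\de_xw(x,y)|\,dx\le2\operatorname{Lip}(F)\operatorname{length}(\Gamma_i)\qquad\text{for }0<y<y_0.
\end{equation}
We can assume that these collars, up to height $y_0$, are disjoint from $c$ and from each other. Let $\varphi:=y/y_0$ on them and $\varphi:=1$ elsewhere.

Let $\kappa(z):=p+\lambda(|z-p|/\eps)(z-p)$, where $\lambda$ is a fixed smooth nondecreasing function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The maps
\[ w_s:=w+s\varphi\,(\kappa(w)-w),\qquad0\le s\le1, \]
form a path in $\X$, and $w_1=p$ near $c$. We have
\[ dw_s=M\,dw+s(\kappa(w)-w)\otimes d\varphi, \]
where the matrix $M$ is bounded, and is the identity outside $w^{-1}(B_{2\eps}(p))$. The second term contributes at most $C\eps|\de_xw|\,|\de_y\varphi|$ to $|Jw_s|$, and we conclude by \eqref{len}.
\end{proof}

\section{The genus of the min-max surface}\label{finalsec}

\begin{proof}[Proof of Theorem \ref{width}]
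Choose $a$ with $\sup_{Z_0}A(U)<a<W$, and families $U_j$ with $\max A(U_j)\le W+\frac1j$. Apply Lemma \ref{tighten} with $\eps:=\frac1j$ and with $\beta$ equal to $0$ on $Z_0$ and to $1$ on $\{A(U_j)\ge a\}$. The new family $V_j$ is in the same class, so $A(V_j(z_j))\ge W$ for some $z_j$. For large $j$ this forces $A(U_j(z_j))\ge a$. Hence $V_j(z_j)$ is harmonic, with energy less than $W+\frac2j$, and Theorem \ref{cpt} applies.
\end{proof}

The other two theorems are deduced from a single statement.

\begin{prop}[paths to a point or to $\D$]\label{paths}
Let $u_0\in\X$, and let $\T$ be either a single map $\{u_1\}\subset\X$ or the set $\D$. Let $W$ be the infimum of $\max A$ over the paths in $\X$ from $u_0$ to $\T$. Assume that $A(u_0)<W<\infty$ and, if $\T=\{u_1\}$, that $A(u_1)<W$. Then there exists $f\in\M$, with area $W$ and index at most one, which is not a local minimizer. If $\T=\D$, it can be chosen either of full type or of index zero.
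\end{prop}

\begin{proof}[Proof of Proposition \ref{paths}]
Let $\K$ be the compact set of surfaces in $\M$ with area $W$. Let $\K_0\subseteq\K$ be the closed subset of those which are not local minimizers. Arguing by contradiction, we assume that every surface in $\K_0$ has positive index, and that the set
\[ \K_1:=\{f\in\K_0:f\text{ has index one}\} \]
is empty if $\T=\{u_1\}$, and contains only surfaces of lower type if $\T=\D$. We will construct a path from $u_0$ to $\T$ on which $A<W$.

The index is lower semicontinuous with respect to $d$, so $\K_1$ is compact. A surface with positive index is not a local minimizer, as we see by applying a flow to the approximations given by Lemma \ref{approx}. Thus $\K_0$ is also open in $\K$. By compactness of $\K\setminus\K_0$, there exists $\rho_0>0$ such that
\begin{equation}\label{sep}
d(\K_0,\K\setminus\K_0)>2\rho_0,\qquad A(u)\ge W\quad\text{if }u\in\X,\ d(u,\K\setminus\K_0)\le\rho_0.
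\end{equation}

\emph{Step 1: a uniform descent.} By compactness, there are a finite-dimensional space of fields $\V$ and $\theta>0$ such that, for each $f\in\K_0$, some unit $X\in\V$ has $q_f(X)<-4\theta$. By Taylor's formula, there exists $s_0>0$ such that
\begin{equation}\label{taylor}
A(F_s^X\circ v)\le A(v)+s\,\ell_v(X)-\theta s^2\qquad\text{for }0\le s\le s_0,
\end{equation}
whenever $A(v)\le W+1$ and $X\in\V$ is a unit field with $q_v(X)<-4\theta$.

\emph{Step 2: cheap collapse.} Assume $\T=\D$. We claim that there exists $\delta>0$ with the following property. Let $v\in\X$ be $\gamma$-harmonic, with $W-\delta\le A(v)\le E(v,\gamma)\le W+\delta$. Suppose that $d(v,\K_1)\le\delta$, or that $(\Sigma,\gamma)$ contains a noncontractible annulus of modulus at least $1/\delta$. Then, for every unit $X\in\V$, the map $F_{s_0}^X\circ v$ can be joined to $\D$ while increasing the area by at most $\theta s_0^2/4$.

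Otherwise, take counterexamples $v_j$ and $X_j\to X$ with $\delta=1/j$, and let $f$ be the limit given by Theorem \ref{cpt}. It has lower type, either because it belongs to $\K_1$ or by part (ii) of that theorem. By part (iii), up to subsequences the maps $w_j:=F_{s_0}^{X_j}\circ v_j$ send noncontractible curves $c_j$ to sets shrinking to a point $p$.

Now $w_j\to w:=F^X_{s_0}\circ f$ with respect to $d$, and $Jw=0$ almost everywhere on $w^{-1}(p)$. Hence
\[ \lim_{\eps\to0}\limsup_{j\to\infty}A\big(w_j;w_j^{-1}(B_{2\eps}(p))\big)=0. \]
Lemma \ref{collapse}, for a fixed small $\eps$ and large $j$, contradicts the choice of $v_j$. This proves the claim. If $\T=\{u_1\}$, we just set $\delta:=1$.

\emph{Step 3: the remaining constants.} All surfaces in the compact set
\[ \K_2:=\{f\in\K_0:d(f,\K_1)\ge\delta/2\} \]
have index at least two. So we can find a finite-dimensional space $\V'\supseteq\V$ and $0<\theta'\le\theta$ such that, for each $f\in\K_2$, the form $q_f+4\theta'\|\cdot\|^2$ has at least two negative eigenvalues on $\V'$. Choose $0<s'\le s_0$ such that \eqref{taylor} holds with $\V',\theta',s'$ in place of $\V,\theta,s_0$, and set
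\[ N(v):=\{X\in\V':\|X\|=1,\ q_v(X)<-4\theta'\}. \]
When $q_v+4\theta'\|\cdot\|^2$ has at least two negative eigenvalues, $N(v)$ is path connected. Indeed, it deformation retracts onto the unit sphere of the negative eigenspace.

Next, choose $0<\rho<\min\{\rho_0,\delta/2\}$ so small that the following hold:
\begin{itemize}
\item if $d(v,\K_0)\le\rho$, then some unit $X\in\V$ has $q_v(X)<-4\theta$, and $|\ell_v(X)|\le\theta's'/4$ for all unit $X\in\V'$;
\item if $d(v,\K_2)\le\rho$, then $N(v)$ is nonempty and path connected.
\end{itemize}
Finally, choose $0<\eta<\min\{1,\delta/2,\theta'(s')^2/4\}$ so small that $A(u_0)<W-4\eta$, and also $A(u_1)<W-4\eta$ if $\T=\{u_1\}$. By Theorem \ref{cpt}, we can require as well that every $\gamma$-harmonic $v\in\X$ with
\begin{equation}\label{top}
W-2\eta\le A(v)\le E(v,\gamma)\le W+\eta
\end{equation}
satisfies $d(v,\K)\le\rho$.

\emph{Step 4: an almost optimal path.} Take a path $U:[0,1]\to\X$ from $u_0$ to $\T$ with $A(U)<W+\eta/2$. Apply Lemma \ref{tighten} with $\eps:=\eta/2$, and with $\beta(0)=0$ and $\beta=1$ on $\{A(U)\ge W-3\eta\}$. If $\T=\{u_1\}$, we take $\beta(1)=0$.

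If $\T=\D$, we take $\beta(1)=1$, and we choose $\gamma_1$ containing a noncontractible cylinder $[-L,L]\times S^1$ in the region where $U(1)$ is constant. Here $L$ is so large that the modulus exceeds $1/\delta$ and the error in Lemma \ref{neck} is less than $\eta$.

Call $v_t$ the resulting path. Whenever $A(v_t)\ge W-2\eta$, the map $v_t$ is harmonic and satisfies \eqref{top}. Only finitely many components of $\{t:A(v_t)>W-2\eta\}$ contain a point where $A(v_t)\ge W-\eta$. Let $[t_1,t_2]$ be the closure of one of them. Since $A(v_{t_1})=W-2\eta$, it follows from \eqref{sep} and connectedness that $d(v_t,\K_0)\le\rho$ on all of $[t_1,t_2]$.

Let $t_*$ be the first time in $[t_1,t_2]$ with $d(v_t,\K_1)\le\delta$, or $t_*:=t_2$ if there is none. Call the interval \emph{terminal} if $d(v_{t_*},\K_1)\le\delta$, or if $\T=\D$ and $t_*=1$. If it is not terminal, then $t_*=t_2$ and $A(v_{t_2})=W-2\eta$. If it is terminal, then $\T=\D$ and Step 2 applies to $v_{t_*}$.

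\emph{Step 5: going below $W$.} We modify the path on these intervals, in increasing order, and we stop at the first terminal one.

Suppose first that $t_*>t_1$. Then $d(v_t,\K_2)\le\rho$ on $[t_1,t_*]$. Choose $X_1\in N(v_{t_1})$ with $\ell_{v_{t_1}}(X_1)\le0$, which is possible after a change of sign. If the interval is not terminal, choose $X_*\in N(v_{t_*})$ with $\ell_{v_{t_*}}(X_*)\le0$. If it is terminal, choose a unit $X_*\in\V$ with $q_{v_{t_*}}(X_*)<-4\theta$.

The condition $X\in N(v_t)$ is open in $(t,X)$, and the sets $N(v_t)$ are path connected. Hence $(t_1,X_1)$ can be joined to $(t_*,X_*)$ by a path of pairs $(t,X)$ satisfying it: subdivide $[t_1,t_*]$ finely, and move $t$ and $X$ alternately.

We now leave $v_{t_1}$ along $F_s^{X_1}\circ v_{t_1}$, for $0\le s\le s'$. On this segment $A\le W-2\eta$, by \eqref{taylor}. Then we follow the maps $F_{s'}^X\circ v_t$ along the path of pairs, on which
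\[ A\le W+\eta+\tfrac14\theta'(s')^2-\theta'(s')^2\le W-\tfrac12\theta'(s')^2. \]
If the interval is not terminal, we return to $v_{t_2}$ along $F_s^{X_*}\circ v_{t_2}$, again with $A\le W-2\eta$.

If it is terminal, we continue instead along $F_s^{X_*}\circ v_{t_*}$, for $s'\le s\le s_0$. Here \eqref{taylor} gives $A\le W-\frac12\theta s^2$. By Step 2, we then reach $\D$ with $A\le W-\frac14\theta s_0^2$.

Suppose now that $t_*=t_1$, so that the interval is terminal. Choose a unit $X_*\in\V$ with $q_{v_{t_1}}(X_*)<-4\theta$ and $\ell_{v_{t_1}}(X_*)\le0$. We follow $F_s^{X_*}\circ v_{t_1}$ for $0\le s\le s_0$, on which $A\le W-2\eta-\theta s^2$, and conclude by Step 2 as before.

Finally, if no interval is terminal, the modified path ends at $v_1$ and has $A<W$. When $\T=\{u_1\}$, we have $v_1=u_1$. When $\T=\D$, we have $A(v_1)<W-\eta$, and Lemma \ref{neck} extends the path to $\D$ with $A<W$. In every case we have contradicted the definition of $W$.
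\end{proof}

\begin{proof}[Proof of Theorem \ref{mp}]
Take $\delta<d(f_0,f_1)$ and $b$ as in Lemma \ref{wall}. By Lemma \ref{approx}, there are $u_0,u_1\in\X_0$ with area less than $b$ and with $d(u_0,f_0)<\delta<d(u_1,f_0)$. They are joined by a path in $\X$, by Lemma \ref{conn}, and on every such path the area reaches $b$. So Proposition \ref{paths} applies with $\T=\{u_1\}$ and $W\ge b>A(f_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta$ and $b$ as in the second part of Lemma \ref{wall}, and $u_0\in\X_0$ with $d(u_0,f_0)<\delta$ and $A(u_0)<b$. Since $\Sigma$ is not a disc, it contains a noncontractible simple closed curve. Multiplying $u_0$ by a cutoff function which vanishes near this curve and equals $1$ near $\de\Sigma$, and interpolating linearly, we obtain a path from $u_0$ to $\D$.

Every path from $u_0$ to $\D$ either meets $\{d(\cdot,f_0)=\delta\}$ or ends in $\D\cap\{d(\cdot,f_0)<\delta\}$. So Proposition \ref{paths} applies with $\T=\D$ and $W\ge b>A(f_0)$.
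\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A surface of lower type with index zero is strictly stable, by hypothesis. It is therefore a local minimizer by Theorem \ref{imthm}, so alternative (ii) of Theorem \ref{main} cannot occur.

In case (i), the given embedding $f_0$ is an isolated local minimizer by Theorem \ref{imthm}. If $f'\in\M$ induces the same varifold, then $f_0^{-1}\circ f'$ is holomorphic and is a homeomorphism between the boundaries. Hence it is a biholomorphism, and $f'$ has full type. Thus Theorem \ref{main} applies.

In case (ii), Theorem \ref{width} with $Z$ a point and $Z_0=\emptyset$ gives $f_0\in\M$ with $A(f_0)=\inf_\X A$; here we use the fact that a suitable constant $U$ can be taken with area arbitrarily close to this infimum, applying Lemma \ref{tighten} and Theorem \ref{cpt} to a minimizing sequence. By Lemma \ref{approx}, $f_0$ has least area in $\M$, so all surfaces in $\M$ with this area have full type. If $f_0$ is not isolated, there are infinitely many of them. If it is isolated, we apply Theorem \ref{main}.
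\end{proof}

\appendix
\section{Three elementary facts}

The first fact goes back to Morrey \cite{morrey}.

\begin{lemma}[almost conformal structures]\label{morrey}
For every $u\in W^{1,2}(\Sigma,\R^n)$ we have $A(u)=\inf_\gamma E(u,\gamma)$, the infimum being over smooth conformal structures.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{morrey}]
We use the notation in the proof of Lemma \ref{tighten}. At each point, $|Ju|$ is the infimum of $\frac12\tr(a\,du^*du)$ over the positive symmetric $a$ with $\det a=1$. Let $a_m$ be a measurable choice of a minimizer under the constraint $\tr a\le m$. Then $E(u,a_m)\to A(u)$ by dominated convergence. Mollifying $a_m$ and normalizing the determinant, we obtain uniformly bounded smooth structures converging to $a_m$ almost everywhere, and their energies converge to $E(u,a_m)$.
\end{proof}

\begin{lemma}[approximation of minimal surfaces]\label{approx}
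Every $f\in\M$ is a limit, with respect to $d$, of maps in $\X_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{approx}]
On each boundary circle write $f=\Gamma_i\circ\psi$, and approximate $\psi$ uniformly by smooth increasing maps of degree one. The harmonic extensions $f_j$ of the new boundary values converge to $f$ uniformly, and smoothly in the interior. By Lemma \ref{layer}, $d(f_j,f)\to0$.

With an arbitrarily small change in $C^0\cap W^{1,2}$, we can make $f_j$ constant on any given number of small interior discs. Remove a smaller disc from each of them and glue in cylinders, mapped onto the segments joining the constant values, so that the domain becomes connected and of genus $g$. The cylinders have zero area, and the new domain can be identified with $\Sigma$.
\end{proof}

\begin{lemma}[connectedness]\label{conn}
Any two maps in $\X_0$ are joined by a path in $\X$.
\end{lemma}

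\begin{proof}[Proof of Lemma \ref{conn}]
Interpolate linearly between lifts of the maps $\psi$. The resulting boundary values $\Gamma_i\circ\psi_t$ are uniformly Lipschitz and continuous in $t$ with respect to $C^0$, hence also with respect to $H^{1/2}$. Their harmonic extensions for a fixed conformal structure form a path in $\X$. Its endpoints are joined to the given maps by linear interpolation.
\end{proof}

\end{document}
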